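\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\dC}{\mathbb{C}}
\newcommand{\dZ}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Non-collapsing of hyperk\"ahler manifolds]{Non-collapsing of hyperk\"ahler manifolds in higher dimensions and applications}
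\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how curvature constrains volume on a complete non-compact, locally irreducible hyperk\"ahler manifold of dimension $4n\geq 8$. We obtain two results which show that gravitational instantons are special to dimension four:
\begin{enumerate}
\item If the curvature decays quadratically, then the volume growth is Euclidean, and the manifold is asymptotically conical.
\item With no assumption on the curvature, the volume grows at least like $R^n$ and the $L^2$ energy grows at least like $R^{n-1}$.
\end{enumerate}
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(X,g)$ be a connected Riemannian manifold of real dimension $4n$. We call it \emph{hyperk\"ahler} when it carries parallel orthogonal complex structures $I,J,K$ with $IJ=K$. Its holonomy group then lies in $\Sp(n)$, and its Ricci curvature vanishes. We call it \emph{locally irreducible} when its universal cover is not a Riemannian product; in particular it is then not flat.

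For $n=1$, the complete non-compact examples with finite \emph{energy} $\int_X|\Rm|^2$ are known as \emph{gravitational instantons}. Sun-Zhang \cite{SZ} proved that a non-flat one has an end of type ALE, ALF, ALG, ALG$^*$, ALH or ALH$^*$; see \cite{GI} for general Ricci-flat 4-manifolds. All these ends have quadratic curvature decay. Apart from the ALE ends they are \emph{collapsed at infinity}, meaning that their volume growth is slower than Euclidean. This paper asks whether such spaces exist for $n\geq2$, and answers in the negative in two ways. Throughout we fix $p\in X$ and write
\[
r\equiv d(p,\cdot),\qquad B_R\equiv B_R(p),\qquad V(R)\equiv\Vol(B_R).
\]

Our first result concerns curvature decay.

\begin{theorem}\label{t:main}
Let $X$ be a complete non-compact, locally irreducible hyperk\"ahler manifold of dimension $4n\geq 8$. Then
\begin{equation}\label{e:main}
\limsup_{r(x)\to\infty}\ |\Rm|^{2n}(x)\cdot V(r(x))>0 .
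\end{equation}
In particular, $|\Rm|=O(r^{-2})$ implies $V(R)\geq cR^{4n}$ for some $c>0$, and $|\Rm|=o(r^{-2})$ is impossible.
\end{theorem}

No assumption is made on the topology of $X$ or on the shape of its end. The exponent $2n$ is optimal, since the limit superior is finite for Calabi's metric on $T^*\dC\mathbb P^n$ \cite{Calabi}. For $n=1$ the statement fails on the Taub-NUT space.

To our knowledge, earlier non-existence results in higher dimensions prescribe a model at infinity. Haskins-Hein-Nordstr\"om \cite{HHN} showed that a simply connected irreducible asymptotically cylindrical Calabi-Yau manifold of complex dimension at least three has full special unitary holonomy. This excludes hyperk\"ahler analogues of ALH spaces. The absence of ALE examples is also known, see \cite{Joyce}. In the other direction, Min \cite{Min} studied hyperk\"ahler metrics of ALF type, which have volume growth $R^{4n-1}$ and curvature tending to zero. Theorem \ref{t:main} shows that a locally irreducible metric with this volume growth never has quadratic curvature decay.

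Calabi-Yau manifolds with Euclidean volume growth and quadratic curvature decay are understood by the work of Sun-Zhang \cite{SJZ} and Conlon-Hein \cite{CH}. Theorem \ref{t:main} removes the volume hypothesis from these results in the hyperk\"ahler case.

\begin{corollary}\label{c:AC}
Let $X$ be a complete non-compact, non-flat hyperk\"ahler manifold of dimension $4n\geq8$ with $|\Rm|=O(r^{-2})$. Suppose $X$ is simply connected or locally irreducible. Then $X$ is asymptotic at a polynomial rate to a non-flat hyperk\"ahler cone with smooth cross-section. In particular $X$ has finite topological type, and $(X,I)$ is a crepant resolution of an affine variety.
\end{corollary}

Our second result concerns the growth of volume and energy, and needs no curvature bound.

\begin{theorem}\label{t:growth}
Let $X$ be a complete non-compact, non-flat hyperk\"ahler manifold of dimension $4n$. Suppose that $X$ is locally irreducible, or that it is simply connected and has no compact de Rham factor. Then there is $c>0$ such that for all large $R$,
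\[
V(R)\geq cR^{n},\qquad \int_{B_R}|\Rm|^2\geq cR^{n-1}.
\]
\end{theorem}

Both exponents are attained by a product of $n$ simply connected ALH gravitational instantons. The bound previously available for the volume is the linear one of Calabi and Yau, which holds for any complete non-compact manifold of non-negative Ricci curvature. For small energy we can drop every hypothesis on the holonomy and the fundamental group.

\begin{theorem}\label{t:energy}
Let $X$ be a complete non-compact, non-flat hyperk\"ahler manifold of dimension $4n$ with
$\liminf_{R\to\infty}R^{-1}\int_{B_R}|\Rm|^2=0$.
Then the universal cover of $X$ is isometric to $Y\times\dR^{4n-4}$ for a hyperk\"ahler $4$-manifold $Y$. If $X$ is simply connected, then $n=1$.
\end{theorem}

Thus every simply connected, non-flat, complete non-compact hyperk\"ahler manifold with finite energy is one of the 4-manifolds treated in \cite{SZ}.

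The plan for Theorem \ref{t:main} resembles that of the proof of $\epsilon$-regularity in \cite[Section 3.4]{SZ}. There one assumes that collapsing occurs at the curvature scale. The collapse produces special directions, the hyperk\"ahler equations reduce to the Laplace equation, and completeness together with a Liouville theorem gives a contradiction. In \cite{SZ} the special directions come from Killing fields on local covers. Killing fields are not enough in higher dimensions: Kronheimer's complete non-flat metric on $T^*\SL(2;\dC)$ \cite{Kronheimer} has a free tri-holomorphic $\SU(2)$ action. We find the directions in the curvature tensor instead. There are three ingredients.

\smallskip

$\bullet$ Positive structures (Section \ref{s:positive}): the tensor $Q=\sum_i\langle R(\cdot,e_i),R(\cdot,e_i)\rangle$ is non-negative and closed in a quaternionic sense, and Busemann functions are quaternionic plurisubharmonic. Theorems \ref{t:growth} and \ref{t:energy} follow by integration by parts (Section \ref{s:growth}).

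\smallskip

$\bullet$ Collapse produces flat directions (Section \ref{ss:mass}): the integral of $\det Q$ is bounded by the left-hand side of \eqref{e:main}. If that quantity vanishes, then the curvature has a non-trivial kernel at every point.

\smallskip

$\bullet$ A Liouville theorem (Section \ref{ss:liouville}): the kernel integrates to complete flat leaves, along which the curvature tensor is harmonic and hence parallel. This traps a leaf in a compact set, which plurisubharmonicity forbids.

\smallskip

Several of our tools have well-known models. The tensor $Q$ is the form which Rozansky-Witten \cite{RW} attach to the theta graph, and Proposition \ref{p:mass} was suggested by the formula of Hitchin-Sawon \cite{HS} for the energy of a compact hyperk\"ahler manifold. The quaternionic Hessian and its Monge-Amp\`ere operator are due to Alesker \cite{Alesker} and Alesker-Verbitsky \cite{AV}. Dinew-Sroka \cite{DS} used cancellations in the hyperk\"ahler curvature to study that operator. Our analysis follows the theory of K\"ahler manifolds with non-negative bisectional curvature. In that theory, plurisubharmonicity of Busemann functions is due to Wu \cite{Wu}, their smoothing by the heat flow to Ni-Tam \cite{NT}, the volume estimate to Chen-Zhu \cite{CZ}, and the use of the Poincar\'e-Lelong equation to Mok-Siu-Yau \cite{MSY}. The point here is that the quaternionic versions of these arguments require no sign condition on the curvature.

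\medskip

\textbf{Notations.}
\begin{itemize}
\item $R(x,y)$ is the curvature endomorphism and $R(x,y,z,w)\equiv\langle R(x,y)z,w\rangle$. The sign is such that $R(x,y,y,x)$ gives the sectional curvature.
\item A \emph{line} is a subspace $L_v\equiv\mathrm{span}\{v,Iv,Jv,Kv\}$ of a tangent space, where $|v|=1$. The symbol $\sum_{e\in L}$ denotes a sum over an orthonormal basis of $L$, and $\{e_i\}$ is an orthonormal basis of the whole tangent space.
\item $\Delta\equiv\sum_i\nabla^2_{e_i,e_i}$, on functions and on tensors.
\item $C$ denotes a positive constant depending only on $n$.
\end{itemize}

\section{Preliminaries}

In this section $X$ is a hyperk\"ahler manifold of dimension $4n$. Types of differential forms, and the operator $\p$, refer to $I$.

\subsection{Curvature identities}

The endomorphism $R(x,y)$ commutes with $I,J,K$. By the pair symmetry of the curvature,
\begin{equation}\label{e:inv}
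R(Ix,Iy)=R(Jx,Jy)=R(Kx,Ky)=R(x,y).
\end{equation}
In particular $R(Jv,Kv)=-R(v,Iv)$. The covariant derivatives of $R$ satisfy the same identities.

\begin{lemma}\label{l:curv}
For every line $L$ and every tangent vector $x$ at the same point,
\begin{enumerate}
\item $\sum_{e\in L}R(x,e)e=0$;
\item $\sum_{e\in L}(\nabla_eR)(e,x)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L=L_v$. The first Bianchi identity and \eqref{e:inv} give
\[
R(x,v,v,x)+R(x,Iv,Iv,x)=R(v,Iv,Ix,x).
\]
If we replace $v$ by $Jv$, then $Iv$ becomes $Kv$ and the right-hand side changes sign. Adding the two equations, we see that the symmetric operator $x\mapsto\sum_{e\in L}R(x,e)e$ has zero quadratic form. This proves (1).

The second Bianchi identity for the vectors $v,Iv,Ix$, together with \eqref{e:inv}, gives
\[
(\nabla_vR)(v,x)+(\nabla_{Iv}R)(Iv,x)=-(\nabla_{Ix}R)(v,Iv).
\]
Again the right-hand side changes sign when $v$ is replaced by $Jv$, and (2) follows.
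\end{proof}

\subsection{Mixed discriminants}

A symmetric 2-tensor $S$ is \emph{hyperhermitian} if it is invariant under $I,J,K$. At each point we can write $S=\sum_{j=1}^n\lambda_j\Pi_{L_j}$, where the $L_j$ are mutually orthogonal lines and $\Pi_L$ is the orthogonal projection to $L$. We set $\det S\equiv\lambda_1\cdots\lambda_n$. The usual trace is $\Tr S=4\sum_j\lambda_j$. The 2-form
\[
\eta_S\equiv S(J\cdot,\cdot)+\sqrt{-1}\,S(K\cdot,\cdot)
\]
has type $(2,0)$, and $\Omega\equiv\eta_g$ is the holomorphic symplectic form. The forms $\eta_S$ make up a real form of $\Lambda^{2,0}$: they are fixed by $\eta\mapsto\overline{\eta(J\cdot,J\cdot)}$, and they form a space of real dimension $n(2n-1)$. The \emph{mixed discriminant} $D$ is defined by
\[
\eta_{S_1}\wedge\cdots\wedge\eta_{S_n}=D(S_1,\ldots,S_n)\,\Omega^n .
\]
It is symmetric and multilinear. An exponent in one of its arguments will mean that the argument is repeated. Diagonalizing, we find
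\begin{equation}\label{e:D}
D(S^n)=\det S,\qquad D(S,g^{n-1})=\frac{\Tr S}{4n},\qquad
D(\Pi_L,S,g^{n-2})=\frac{\Tr(S|_{L^\perp})}{4n(n-1)}.
\end{equation}
For the last formula we assume $n\geq2$, and use that $\eta_{\Pi_L}\wedge\eta_S$ depends only on $S|_{L^\perp}$. The next lemma is standard, see \cite{Alesker,AV}.

\begin{lemma}\label{l:mixed}
If $S_1,\ldots,S_n\geq0$, then $D(S_1,\ldots,S_n)\geq0$ and
\[
|\eta_{S_2}\wedge\cdots\wedge\eta_{S_n}|\leq C\,D(g,S_2,\ldots,S_n).
\]
\end{lemma}

\begin{proof}
For the first claim we may assume $S_j=\Pi_{L_j}$ for arbitrary lines $L_j$. The projections define a quaternionic linear map $A$ from the tangent space to $\bigoplus_jL_j$. After identifying these two spaces by a quaternionic isometry, we have $n!\,D(S_1,\ldots,S_n)=\det_{\dC}A$. The complex determinant of a quaternionic linear map is real and non-negative, so the first claim holds.

It follows that $|D(S,S_2,\ldots,S_n)|\leq D(g,S_2,\ldots,S_n)$ whenever $-g\leq S\leq g$. This gives the second claim, because the forms $\eta_S$ span $\Lambda^{2,0}$ and the wedge pairing with $\Lambda^{2n-2,0}$ is non-degenerate.
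\end{proof}

In particular $D$ is real, and it is monotone in each argument on non-negative tensors.

\subsection{Closed tensors}

\begin{definition}
A hyperhermitian tensor field $S$ is \emph{closed} if $\p\eta_S=0$. The \emph{quaternionic Hessian} $H(u)$ of a function $u$ is the hyperhermitian part of $\nabla^2u$, that is,
\[
H(u)(v,v)=\frac14\sum_{e\in L_v}\nabla^2u(e,e),\qquad |v|=1.
\]
\end{definition}

Clearly $g$ is closed and $\Tr H(u)=\Delta u$. We have $d(du\circ J)=-2h(J\cdot,\cdot)$, where $h$ is the $J$-invariant part of $\nabla^2u$. Taking $(2,0)$ parts gives
\begin{equation}\label{e:ddJ}
\eta_{H(u)}=-\p\big((du\circ J)^{1,0}\big).
\end{equation}
Hence $H(u)$ is closed.

\begin{lemma}\label{l:laplace}
If $S$ is closed, then $\Delta S=H(\Tr S)$.
\end{lemma}

\begin{proof}
Let $|v|=1$ and $L=L_v$. The definition of $\eta_S$ gives
\begin{gather*}
\eta_S(Jv,y)=-S(v,y)-\sqrt{-1}\,S(Iv,y),\qquad
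\eta_S(y,v)=-S(Jv,y)-\sqrt{-1}\,S(Kv,y),\\
\eta_S(v,Jv)=S(v,v).
\end{gather*}
We evaluate $\p\eta_S=0$ on the $(1,0)$ parts of $v,Jv,y$, using $2\nabla_{x^{1,0}}=\nabla_x-\sqrt{-1}\,\nabla_{Ix}$. The real part of the resulting equation is
\begin{equation}\label{e:closed}
\sum_{e\in L}(\nabla_eS)(e,y)=(\nabla_yS)(v,v).
\end{equation}
Summing over $n$ mutually orthogonal lines yields $\Div S=\frac14d\Tr S$. Now we put $y=e_i$ in \eqref{e:closed}, differentiate in the direction $e_i$, and sum over $i$. Commuting derivatives, we obtain
\[
(\Delta S)(v,v)=\sum_{e\in L}(\nabla_e\Div S)(e)-\sum_i\sum_{e\in L}\Big(S(R(e_i,e)e,e_i)+S(e,R(e_i,e)e_i)\Big).
\]
The first curvature term vanishes by Lemma \ref{l:curv}(1), and the second because $X$ is Ricci-flat. What remains is $H(\Tr S)(v,v)$.
\end{proof}

\begin{lemma}[Integration by parts]\label{l:stokes}
Let $S_2,\ldots,S_n$ be closed and non-negative. For a smooth function $u$ and a compactly supported Lipschitz function $\chi$,
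\[
\Big|\int_X\chi\,D(H(u),S_2,\ldots,S_n)\Big|\leq C\int_X|\nabla\chi|\,|\nabla u|\,D(g,S_2,\ldots,S_n).
\]
\end{lemma}

\begin{proof}
The form $\Omega^n\wedge\bar\Omega^n$ is a non-zero constant multiple of the volume form. Apply Stokes' theorem to
\[
\chi\,(du\circ J)^{1,0}\wedge\eta_{S_2}\wedge\cdots\wedge\eta_{S_n}\wedge\bar\Omega^n .
\]
On this form $d=\p$ for degree reasons. The estimate then follows from \eqref{e:ddJ} and Lemma \ref{l:mixed}.
\end{proof}

\subsection{Heat flow}

From now on $X$ is complete. Since it is Ricci-flat, its heat kernel satisfies the Li-Yau estimates \cite{LY}
\begin{equation}\label{e:LY}
\cK(x,y,t)+\sqrt t\,|\nabla_x\cK(x,y,t)|\leq\frac{C}{\Vol(B_{\sqrt t}(x))}\exp\Big(-\frac{d(x,y)^2}{Ct}\Big).
\end{equation}
By volume doubling, the integral of the right-hand side in $y$ is at most $C$. The semigroup $e^{t\Delta}$ preserves constants and does not increase Lipschitz constants.

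The hyperhermitian tensors form a parallel subbundle, so $e^{t\Delta}$ also acts on them, with a smooth kernel dominated by $\cK$. It preserves non-negativity, as one sees from the tensor maximum principle on an exhaustion by compact domains. On functions and on tensors, a solution of the heat equation which is bounded in $L^2$ or in $L^\infty$ is determined by its initial value.

\begin{lemma}\label{l:heat}
Let $f$ be a compactly supported Lipschitz function and let $\epsilon\geq 0$. If $H(f)\geq-\epsilon g$ in the sense of distributions, then $H(e^{t\Delta}f)\geq-\epsilon g$ for all $t>0$.
\end{lemma}

\begin{proof}
First let $f$ be any smooth compactly supported function, and put $w=e^{t\Delta}f$. By Lemma \ref{l:laplace}, $\p_tH(w)=H(\Delta w)=\Delta H(w)$. Bochner's formula, integrated against cut-off functions, gives $\|\nabla^2w\|_{L^2}\leq\|\Delta w\|_{L^2}\leq\|\Delta f\|_{L^2}$. By uniqueness,
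\[
H(e^{t\Delta}f)=e^{t\Delta}H(f).
\]
Both heat kernels are smooth, so this identity extends to compactly supported distributions.

Now let $f$ be as in the statement. Choose a smooth compactly supported $\chi$ with $0\leq\chi\leq1$ and $\chi=1$ near the support of $f$. Then $H(f)+\epsilon\chi g\geq0$, and hence $H(e^{t\Delta}f)\geq-\epsilon(e^{t\Delta}\chi)g\geq-\epsilon g$.
\end{proof}

We also need Hamilton's strong maximum principle \cite{Hamilton} in the following form.

\begin{lemma}\label{l:strong}
Let $S_t\geq0$ solve $\p_tS_t=\Delta S_t$ on $X\times(0,1]$. Then there is $t_0>0$ such that for $t\in(0,t_0]$, the kernel of $S_t$ is a parallel subbundle whose rank does not depend on $t$.
\end{lemma}

\begin{proof}
Let $k$ be the largest dimension of a kernel on $X\times(0,1]$, attained at $(x_0,t_0)$. We may assume $k>0$. The sum of the $k$ smallest eigenvalues of $S_t$ is a non-negative supersolution of the heat equation in the barrier sense; barriers are obtained by extending eigenvectors by radial parallel transport. This sum vanishes at $(x_0,t_0)$, and therefore on $X\times(0,t_0]$. So the kernel has constant dimension $k$ there. For a local section $v$ of the kernel, differentiating $S_tv=0$ gives
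\[
0=(\p_tS_t)(v,v)=(\Delta S_t)(v,v)=2\sum_iS_t(\nabla_{e_i}v,\nabla_{e_i}v).
\]
Hence each $\nabla_{e_i}v$ lies in the kernel.
\end{proof}

\section{Positive structures on a hyperk\"ahler manifold}\label{s:positive}

In this section we construct two closed non-negative tensors. The first is local and comes from the curvature. The second is global and comes from a ray.

\subsection{The curvature form}

Define
\[
Q(x,y)\equiv\sum_i\langle R(x,e_i),R(y,e_i)\rangle,\qquad q\equiv\Tr Q=|\Rm|^2 .
\]
Then $Q\geq0$, and $Q$ is hyperhermitian by \eqref{e:inv}. Its kernel is the \emph{nullity space} $\{v\mid R(v,\cdot)=0\}$.

\begin{proposition}\label{p:Q}
The tensor $Q$ is closed.
\end{proposition}

\begin{proof}
Consider the 4-form
\[
\Theta(x,y,z,w)\equiv\langle R(x,y),R(z,w)\rangle-\langle R(x,z),R(y,w)\rangle+\langle R(x,w),R(y,z)\rangle .
\]
It is a constant multiple of the first Pontryagin form, so it is closed. It has type $(2,2)$, so $\p\Theta=0$. By \eqref{e:inv} we have $\sum_iR(e_i,Je_i)=0$ and $R(y,Je_i)=-R(Jy,e_i)$. Therefore
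\[
\sum_i\Theta(x,y,e_i,Je_i)=Q(x,Jy)-Q(Jx,y)=-2Q(Jx,y),
\]
and the same holds with $K$ in place of $J$. Thus $\eta_Q$ is a constant multiple of the contraction of $\Theta$ with the bivector $\sum_ie_i\wedge(J+\sqrt{-1}K)e_i$. This bivector is parallel and has type $(0,2)$, so contraction with it commutes with $\p$. Hence $\p\eta_Q=0$.
\end{proof}

\subsection{Busemann functions}

\begin{lemma}[Hessian comparison]\label{l:comparison}
Let $\rho=d(z,\cdot)$ for some $z\in X$. Away from the cut locus of $z$ we have $H(\rho^2)\leq2g$.
\end{lemma}

\begin{proof}
Let $c:[0,1]\to X$ be the minimizing geodesic from $z$ to $x$. Let $e\in T_xX$ be a unit vector, extended by parallel transport along $c$. The index lemma, applied to the field $te(t)$, gives
\[
\frac12\nabla^2\rho^2(e,e)\leq\int_0^1\big(1-t^2R(c',e,e,c')\big)\,dt .
\]
Parallel transport takes lines to lines. When we average over an orthonormal basis of a line, the curvature term vanishes by Lemma \ref{l:curv}(1).
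\end{proof}

\begin{proposition}\label{p:psh}
Let $X$ be complete and non-compact. Then at least one of the following holds.
\begin{enumerate}
\item $X$ is a Riemannian product $\dR\times X'$.
\item There is a smooth function $b$ with $|\nabla b|\leq1$ and $H(b)\geq0$, such that $\ker H(b)$ is a parallel subbundle different from $TX$.
\end{enumerate}
In particular, if $X$ is locally irreducible, then there is a smooth $b$ with $|\nabla b|\leq1$ and $H(b)>0$ everywhere.
\end{proposition}

\begin{proof}
Let $\gamma$ be a ray, put $\rho_s=d(\gamma(s),\cdot)$, and let $\beta=\lim_{s\to\infty}(s-\rho_s)$ be the Busemann function. Fix a smooth, non-increasing, compactly supported function $\varphi$ on $[0,\infty)$ with $\varphi'(1)=-\frac12$. Set
\[
f_s\equiv s\,\varphi(\rho_s^2/s^2).
\]
Each $f_s$ has compact support, and $|\nabla f_s|\leq C$. Since $\rho_s=s-\beta+o(1)$ locally uniformly, we have $f_s-s\varphi(1)\to\beta$ locally uniformly.

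By Lemma \ref{l:comparison} and $\varphi'\leq0$, we have $H(f_s)\geq-Cs^{-1}g$ almost everywhere. The function $\rho_s^2$ is locally semiconcave, so $f_s$ is locally semiconvex, and the singular part of its Hessian is non-negative. The inequality therefore holds in the sense of distributions. Lemma \ref{l:heat} now gives $H(e^{t\Delta}f_s)\geq-Cs^{-1}g$.

Put $\beta_t\equiv e^{t\Delta}\beta$. By \eqref{e:LY} and the uniform Lipschitz bound, $e^{t\Delta}f_s-s\varphi(1)$ converges to $\beta_t$ locally uniformly. Hence $H(\beta_t)\geq0$. Also $|\nabla\beta_t|\leq1$.

By Lemma \ref{l:laplace}, $H(\beta_t)$ solves the heat equation, so Lemma \ref{l:strong} applies to it. If the kernel is not all of $TX$, then $b=\beta_{t_0}$ satisfies (2). Otherwise $\Delta\beta_t=0$ for $t\leq t_0$, so $\beta$ is harmonic. It is then smooth with $|\nabla\beta|\equiv1$, and Bochner's formula gives $\nabla^2\beta=0$. This is case (1).
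\end{proof}

\section{Growth of volume and energy}\label{s:growth}

Both theorems of this section rest on an inequality of Chern-Levine-Nirenberg type.

\begin{lemma}\label{l:CLN}
Let $b$ be smooth with $|\nabla b|\leq1$ and $S\equiv H(b)\geq0$. Let $1\leq k\leq n$, and let $P_{k+1},\ldots,P_n$ be closed and non-negative. Then for all $R>0$,
\[
\int_{B_R}D(S^k,P_{k+1},\ldots,P_n)\leq\frac{C}{R^k}\int_{B_{2^kR}}D(g^k,P_{k+1},\ldots,P_n).
\]
\end{lemma}

\begin{proof}
Take $0\leq\chi\leq1$ with $\chi=1$ on $B_R$, $\chi=0$ outside $B_{2R}$, and $|\nabla\chi|\leq R^{-1}$. Lemma \ref{l:stokes} replaces one argument $S$ by $g$, at the cost of a factor $CR^{-1}$ and of doubling the radius. We repeat this $k$ times.
\end{proof}

\subsection{Proof of Theorem \ref{t:growth}}

There is a smooth function $b$ with $|\nabla b|\leq1$ and $S=H(b)>0$. If $X$ is locally irreducible, this is Proposition \ref{p:psh}. In the simply connected case, the de Rham factors of $X$ are hyperk\"ahler and non-compact. We add the functions given by Proposition \ref{p:psh} on the irreducible factors and the function $(1+|x|^2)^{1/2}$ on the flat factor, and then divide by a constant.

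By Lemma \ref{l:CLN} and \eqref{e:D},
\[
\int_{B_R}\det S\leq\frac{C}{R^n}V(2^nR),\qquad
\int_{B_R}D(S^{n-1},Q)\leq\frac{C}{R^{n-1}}\int_{B_{2^{n-1}R}}q .
\]
Both left-hand sides are non-decreasing in $R$. The first is positive. The second is positive as soon as $B_R$ contains a point where $Q\neq0$. The theorem follows. \qed

\subsection{Proof of Theorem \ref{t:energy}}

We may assume $n\geq2$. If $X$ were a product $\dR\times X'$, then $X'$ would be non-flat, and the energy would grow at least linearly. So case (2) of Proposition \ref{p:psh} holds. Put $S=H(b)$. Then $E\equiv(\ker S)^\perp$ is a non-zero parallel subbundle, invariant under $I,J,K$. By Lemma \ref{l:CLN},
\[
\int_{B_R}D(S,Q,g^{n-2})\leq\frac CR\int_{B_{2R}}q .
\]
The right-hand side tends to zero along a sequence $R\to\infty$. Hence $D(S,Q,g^{n-2})\equiv0$.

If $L\subset E$ is a line, then $S\geq\lambda\Pi_L$ for some $\lambda>0$. By monotonicity and \eqref{e:D}, $Q$ vanishes on $L^\perp$, so $L^\perp\subset\ker Q$. If $E$ contained two orthogonal lines, we would get $Q\equiv0$, and $X$ would be flat. Therefore $E$ has real rank four and $E^\perp\subset\ker Q$. By de Rham's theorem the universal cover is $Y\times\dR^{4n-4}$.

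Finally, the energy of $Y\times\dR^{4n-4}$ grows at least like $R^{4n-4}$. So $X$ is not simply connected when $n\geq2$. \qed

\section{Collapsing at infinity}

\subsection{Main result}

We prove the following quantitative form of Theorem \ref{t:main}.

\begin{theorem}\label{t:quant}
Let $X$ be a complete non-compact, locally irreducible hyperk\"ahler manifold of dimension $4n\geq8$. Suppose
\[
\Lambda\equiv\limsup_{r(x)\to\infty}|\Rm|^{2n}(x)\cdot V(r(x))<\infty .
\]
Then
\[
0<\int_X\det Q\leq C\Lambda .
\]
\end{theorem}

The upper bound comes from Section \ref{ss:mass}, and the lower bound from Section \ref{ss:liouville}.

\subsection{The mass of the curvature form}\label{ss:mass}

\begin{proposition}\label{p:mass}
Let $X$ be a complete hyperk\"ahler manifold of dimension $4n$ with bounded curvature. For $R>0$ put
\[
m(R)\equiv\frac1{V(R)}\int_{B_R}q+\sup_{X\setminus B_{R/2}}q .
\]
Then
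\[
\int_{B_R}\det Q\leq C\,V(R)\,m(R)^n .
\]
\end{proposition}

\begin{proof}
The idea is to spread $Q$ out to the scale $R$ by the heat flow. This changes $Q$ by a quaternionic Hessian, and so it changes the mass only by a boundary term. We write $m=m(R)$.

\smallskip
\textbf{Step 1 (the heat flow of $Q$).} Define
\[
w_t\equiv e^{t\Delta}q,\qquad u_t\equiv\int_0^tw_s\,ds,\qquad Q_t\equiv Q+H(u_t).
\]
By Proposition \ref{p:Q}, $Q_t$ is closed. Its trace is $q+\Delta u_t=w_t$. By Lemma \ref{l:laplace},
\[
\p_tQ_t=H(w_t)=\Delta Q_t .
\]
Since $X$ is Ricci-flat with bounded curvature, all covariant derivatives of the curvature are bounded. Schauder estimates, applied after pulling back by exponential maps, then bound $\nabla^2w_t$ on finite time intervals. So $Q_t$ is a bounded solution, and $Q_t=e^{t\Delta}Q\geq0$. In particular
\[
0\leq Q_t\leq w_t\,g .
\]

\smallskip
\textbf{Step 2 (pointwise estimates).} From now on $t=R^2$. We claim that
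\begin{equation}\label{e:pointwise}
w_t\leq Cm\quad\text{on }B_{2R},\qquad |\nabla u_t|\leq CRm\quad\text{on }B_{2R}\setminus B_R .
\end{equation}
Write $q=q'+q''$, where $q'$ equals $q$ on $B_{R/2}$ and vanishes elsewhere. Then $0\leq q''\leq m$ and $\int_Xq'\leq mV(R)$. By \eqref{e:LY},
\[
e^{s\Delta}q''\leq m,\qquad|\nabla e^{s\Delta}q''|\leq Cs^{-1/2}m .
\]
For $x\in B_{2R}$ and $s\leq R^2$, the Bishop-Gromov inequality gives
\[
\Vol(B_{\sqrt s}(x))\geq\Big(\frac{\sqrt s}{3R}\Big)^{4n}V(R).
\]
Taking $s=R^2$ in \eqref{e:LY}, we get $e^{t\Delta}q'\leq Cm$ on $B_{2R}$. This proves the first estimate. If $x\in B_{2R}\setminus B_R$, then $x$ has distance at least $R/2$ from $B_{R/2}$. So for $s\leq R^2$,
\[
|\nabla e^{s\Delta}q'|(x)\leq Cs^{-1/2}\Big(\frac R{\sqrt s}\Big)^{4n}e^{-R^2/(Cs)}\,m\leq Cs^{-1/2}m .
\]
Integrating over $s\in(0,R^2]$ proves the second estimate.

\smallskip
\textbf{Step 3 (comparison of the masses).} By multilinearity,
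\[
\det Q=\det Q_t-\sum_{k=0}^{n-1}D\big(H(u_t),Q^k,Q_t^{\,n-1-k}\big).
\]
Let $\chi$ be the cut-off function from the proof of Lemma \ref{l:CLN}. On $B_{2R}\setminus B_R$, both $Q$ and $Q_t$ lie between $0$ and $Cm\,g$. Using Lemma \ref{l:stokes} and \eqref{e:pointwise}, we obtain
\[
\int_X\chi\det Q\leq\int_{B_{2R}}w_t^n+C\int_{B_{2R}\setminus B_R}\frac1R\cdot Rm\cdot m^{n-1}\leq C\,V(2R)\,m^n .
\]
Since $\det Q\geq0$ and $V(2R)\leq CV(R)$, the proof is complete.
\end{proof}

\subsection{A Liouville theorem}\label{ss:liouville}

We now study the case in which the curvature has a kernel at every point. We use the following classical theorem, see \cite{Maltz}. On a complete Riemannian manifold, let $U$ be the open set where the nullity space has minimal dimension. Over $U$ the nullity spaces form a smooth integrable distribution, and its leaves are totally geodesic, flat and \emph{complete}.

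\begin{lemma}\label{l:harmonic}
Let $L$ be a line contained in $\ker Q$. Then $\sum_{e\in L}\nabla^2_{e,e}R=0$.
\end{lemma}

\begin{proof}
Differentiating the second Bianchi identity gives
\[
(\nabla^2_{e,e}R)(x,y)=(\nabla^2_{e,x}R)(e,y)-(\nabla^2_{e,y}R)(e,x).
\]
For $e\in L$ we have $R(e,\cdot)=0$, so the derivatives on the right-hand side commute. Thus
\[
\sum_{e\in L}(\nabla^2_{e,e}R)(x,y)=\sum_{e\in L}(\nabla^2_{x,e}R)(e,y)-\sum_{e\in L}(\nabla^2_{y,e}R)(e,x).
\]
Lemma \ref{l:curv}(2) holds for every line at every point. So it is a parallel linear condition on $\nabla R$, and it is inherited by $\nabla_x\nabla R$ and $\nabla_y\nabla R$. Hence both sums vanish.
\end{proof}

\begin{proposition}\label{p:liouville}
Let $X$ be a complete non-compact, locally irreducible hyperk\"ahler manifold whose curvature tends to zero at infinity. Then $\det Q$ does not vanish identically.
\end{proposition}

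\begin{proof}
Suppose $\det Q\equiv0$. Then the minimal dimension of $\ker Q$ is $4k$ for some $k\geq1$. Since $X$ is not flat, $k<n$, and so $\Rm\neq0$ on $U$. The universal cover of a leaf in $U$ is a totally geodesic isometric immersion
\[
\iota:\dR^{4k}\to X,
\]
whose tangent spaces are the kernels of $Q$. Each of these is an orthogonal sum of lines.

The bundle $\iota^*TX$ is flat, because $R(v,\cdot)=0$ for $v$ tangent to the leaf. Choose a parallel orthonormal frame of this bundle. As $\iota$ is totally geodesic, Lemma \ref{l:harmonic} says that the components of $\Rm$ in this frame are harmonic functions on $\dR^{4k}$. They are bounded, so they are constant by Liouville's theorem. Hence $|\Rm|$ is a positive constant along the leaf. Since the curvature tends to zero at infinity, the image of $\iota$ lies in a compact subset of $X$.

Let $b$ be the function from Proposition \ref{p:psh}. On this compact set $H(b)\geq\delta g$ for some $\delta>0$. The Laplacian of $b\circ\iota$ is the trace of $\nabla^2b$ over a sum of lines, which equals the trace of $H(b)$ over the same space. Therefore
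\[
\Delta(b\circ\iota)\geq4k\delta,\qquad|\nabla(b\circ\iota)|\leq1\qquad\text{on }\dR^{4k}.
\]
The divergence theorem on a Euclidean ball of radius $\rho$ gives $\delta\rho\leq1$. This is false for large $\rho$.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{t:quant}]
A complete non-compact Ricci-flat manifold has infinite volume. So $\Lambda<\infty$ implies that the curvature is bounded and tends to zero at infinity. The lower bound now follows from Proposition \ref{p:liouville}.

For the upper bound, fix $\Lambda'>\Lambda$ and put $a\equiv(\Lambda')^{1/n}$. There is $r_0$ such that
\[
q(x)\leq a\,V(r(x))^{-1/n}\qquad\text{whenever }r(x)\geq r_0 .
\]
The function $V$ is continuous and strictly increasing. Hence $x\mapsto V(r(x))$ pushes the volume measure forward to Lebesgue measure on $[0,\infty)$. Since $n\geq2$, for all large $R$ we have
\begin{equation}\label{e:n2}
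\int_{B_R}q\leq\int_{B_{r_0}}q+a\int_0^{V(R)}v^{-1/n}\,dv\leq3a\,V(R)^{1-1/n}.
\end{equation}
Also $V(R)\leq2^{4n}V(R/2)$, so $q\leq16a\,V(R)^{-1/n}$ outside $B_{R/2}$. Together these give $m(R)\leq19a\,V(R)^{-1/n}$. By Proposition \ref{p:mass},
\[
\int_{B_R}\det Q\leq C\Lambda' .
\]
We let $R\to\infty$ and then $\Lambda'\to\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
If the limit superior in \eqref{e:main} is infinite, there is nothing to prove. Otherwise it is positive by Theorem \ref{t:quant}.

By the Bishop-Gromov inequality, $V(R)/R^{4n}$ decreases to a finite limit $\theta\geq0$. If $A\equiv\limsup r^2|\Rm|$ is finite, then $\Lambda=A^{2n}\theta$. Hence both $A$ and $\theta$ are positive.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:AC}]
We first check that $X$ is locally irreducible. Suppose instead that $X$ is simply connected and is a non-trivial product $Y\times Z$, where we may take $Y$ non-flat. The curvature tends to zero at infinity, so $Z$ is compact. Being compact and simply connected, $Z$ is not flat. By the same argument $Y$ is compact, which is a contradiction.

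By Theorem \ref{t:main}, $X$ has Euclidean volume growth. Moreover $(X,I)$ is Calabi-Yau, with parallel holomorphic volume form $\Omega^n$. The main theorem of \cite{SJZ} states that a complete Calabi-Yau manifold with Euclidean volume growth and quadratic curvature decay is asymptotic, at a polynomial rate and with all derivatives, to a Calabi-Yau cone with smooth cross-section. By \cite{CH}, every such asymptotically conical manifold is a crepant resolution of an affine variety.

Under rescaling, the parallel triple $I,J,K$ subconverges to a parallel triple on the cone, so the cone is hyperk\"ahler. If the cone were flat, we would have $|\Rm|=o(r^{-2})$, contrary to Theorem \ref{t:main}.
\end{proof}

\section{Discussions and questions}

\subsection{The role of the hypotheses}

Propositions \ref{p:mass} and \ref{p:liouville} hold for every $n\geq1$. The assumption $n\geq2$ enters the proof of Theorem \ref{t:quant} only in \eqref{e:n2}, where it makes the contribution of a compact set negligible. For $n=1$, $\det Q$ is a multiple of the energy density itself, and Proposition \ref{p:mass} carries no information.

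Some irreducibility is needed, as the product of the Taub-NUT space with a flat 4-torus shows. The hyperk\"ahler condition cannot be weakened to the Calabi-Yau condition. For example, Calabi's ALE metric on the resolution of $\dC^4/\dZ_4$ \cite{Calabi} is locally irreducible, has finite energy, and has faster than quadratic curvature decay.

\subsection{Asymptotically conical spaces}

Corollary \ref{c:AC} reduces the classification under quadratic curvature decay to the asymptotically conical case. We have not carried out this last step.

\begin{question}
For $n\geq2$, is every non-flat asymptotically conical hyperk\"ahler manifold with smooth cross-section homothetic to Calabi's metric on $T^*\dC\mathbb P^n$?
\end{question}

This is closely related to the classification of isolated symplectic singularities which admit a crepant resolution; see \cite{CMSB,WW}.

\subsection{Weaker curvature decay}

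On a K\"ahler manifold with non-negative bisectional curvature, positive at some point, quadratic decay of the average scalar curvature already forces Euclidean volume growth \cite{Liu}. Proposition \ref{p:mass} involves a supremum, so it does not answer the corresponding question here.

\begin{question}
Let $X$ be complete, non-compact and locally irreducible, with $n\geq2$. Does the bound $\int_{B_R}|\Rm|^2=O(R^{-4}V(R))$ imply Euclidean volume growth?
\end{question}

\end{document}
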